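\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}{Remark}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cW}{\mathcal W}
\newcommand{\Fa}{F^\infty_{\A}(\alpha)}
\newcommand{\Oa}{O^\infty_{\A}(\alpha)}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\diff}{\mathrm{Diff}^\infty_0(\A,\omega)}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Pseudo-rotations with Brjuno rotation number]{On pseudo-rotations of the annulus with Brjuno rotation number, and a question of Herman}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every smooth area preserving pseudo-rotation of the annulus is a $C^\infty$-limit of conjugates of the rotation $R_\alpha$, and is $C^\infty$-rigid, when its rotation number $\alpha$ lies in an explicit class containing all non-Brjuno numbers and some Brjuno numbers. For every $\alpha$ outside a slightly larger class, we construct a $C^\infty$ area preserving pseudo-rotation which is not $C^0$-rigid, and so is not even topologically conjugate to $R_\alpha$. This applies to every Diophantine $\alpha$, and answers questions of Herman and of Bramham in the negative.
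\end{abstract}
\maketitle

\section{Introduction}

\subsection{Results}
Let $\A=\R/\Z\times[-\frac12,\frac12]$ and $\omega=dx\wedge dy$. We write $\diff$ for the group of smooth area preserving diffeomorphisms isotopic to the identity. A \emph{pseudo-rotation} is an element of this group without periodic points. For irrational $\alpha$, let $\Fa$ be the set of pseudo-rotations with rotation number $\alpha$, and let
\[
\Oa:=\{hR_\alpha h^{-1}\mid h\in\diff\},\qquad R_\alpha(x,y)=(x+\alpha,y).
\]
Closures are taken in the $C^\infty$-topology. Bramham and Zhang \cite{BZ} proved that
\begin{equation}\label{closure}
\Fa=\overline{\Oa}
\end{equation}
for a Baire generic $\alpha$. They also report that Avila and Krikorian have announced \eqref{closure} for all non-Brjuno $\alpha$, that is, when the continued fraction denominators satisfy $\sum q_n^{-1}\log q_{n+1}=\infty$.

Let $\log^*q$ be the number of times $\log$ must be applied to $q$ to reach a value at most $1$. For $\kappa>1$ set
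\[
\cA_\kappa:=\Big\{\alpha\in(0,1)\setminus\mathbb Q\ \Big|\ \limsup_{n\to\infty}\ \kappa^{\log^*q_n}\,\frac{\log q_{n+1}}{q_n}=\infty\Big\}.
\]
Each $\cA_\kappa$ consists of Liouville numbers and strictly contains the non-Brjuno numbers (Lemma \ref{L:arith}).

\begin{thm}\label{T1}
The equality \eqref{closure} holds for every $\alpha\in\cA_{1.01}$. Moreover, for each $f\in\Fa$ there are $h_j\in\diff$ and $n_j\to\infty$ such that, in the $C^\infty$-topology,
\begin{equation}\label{three}
h_jR_\alpha h_j^{-1}\to f,\qquad h_j^{-1}fh_j\to R_\alpha,\qquad f^{q_{n_j}}\to\id .
\end{equation}
\end{thm}

\begin{corollary}
For every $\alpha\in\cA_{1.01}$, a $C^\infty$-generic element of $\Fa$ is weakly mixing.
\end{corollary}
\begin{proof}
Fayad and Saprykina \cite{FS} proved that weak mixing is generic in $\overline{\Oa}$ for every Liouville $\alpha$.
\end{proof}

For Diophantine $\alpha$, Herman \cite{H98} asked whether the stronger equality $\Fa=\Oa$ holds, as its analogue does on the circle. Our second result shows that it never does. Recall that $f$ is \emph{$C^0$-rigid} if $f^{n_j}\to\id$ uniformly for some $n_j\to\infty$.

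\begin{thm}\label{T2}
Suppose the irrational number $\alpha$ lies in none of the sets $\cA_\kappa$. Then there are a pseudo-rotation $f\in\overline{\Oa}$, equal to $R_\alpha$ near $\partial\A$, and two points $z^+\ne z^-$ with
\[
d\big(f^t(z^+),f^t(z^-)\big)\to0\qquad\text{as }|t|\to\infty .
\]
In particular $f$ is not $C^0$-rigid, and is not topologically conjugate to a rotation.
\end{thm}

The hypothesis holds whenever $\log q_{n+1}=O(q_n/\log\log q_n)$. So it holds for all Diophantine numbers and for many Liouville numbers. Collapsing boundary circles gives the same examples on the disc and on the sphere.

\begin{corollary}\label{C2}
For every irrational $\alpha$, the set $\Oa$ is not closed and $\Fa\neq\Oa$. For every Diophantine $\alpha$, some $f\in\Fa$ has no sequence of smooth area preserving conjugates converging to $R_\alpha$ in the $C^\infty$-topology.
\end{corollary}
\begin{proof}
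The first statement follows from Theorem \ref{T2} for Diophantine $\alpha$, and from \cite{FS} for Liouville $\alpha$. For Diophantine $\alpha$, every element of $\Fa$ close enough to $R_\alpha$ is conjugate to it \cite{FK09}. So the map of Theorem \ref{T2} proves the second statement.
\end{proof}

\begin{rema}
By Theorem \ref{T2}, the arithmetic condition for the full conclusion \eqref{three} is optimal up to the value of $\kappa$. We do not determine the best $\kappa$. Nor do we decide whether \eqref{closure} alone holds for all irrational $\alpha$, since our examples belong to $\overline{\Oa}$. Theorem \ref{T3} below does show, for every Liouville $\alpha$, that $\overline{\Oa}$ contains all $f\in\Fa$ for which $\|Df^n\|$ grows at most polynomially.
\end{rema}

\subsection{Related literature}

\subsubsection{Approximation by conjugates of rotations}
The model for \eqref{closure} is the theory of Herman and Yoccoz \cite{H79,Y84,Y95}. A smooth circle diffeomorphism with irrational rotation number is a limit of conjugates of the rotation, and is itself such a conjugate in the Diophantine case. On the disc, Bramham \cite{B2} obtained $C^0$-approximations by periodic maps for all rotation numbers. Besides the non-Brjuno case, Avila and Krikorian have announced the first two limits in \eqref{three} for all $\alpha$, provided $f$ is near a rigid rotation; see \cite[\S3]{FK18}. Our proof of Theorem \ref{T1} uses neither announcement, and involves no renormalization.

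\subsubsection{Rigidity}
Bramham \cite{Br} proved $C^0$-rigidity for sufficiently Liouvillean rotation numbers. Avila, Fayad, Le Calvez, Xu and Zhang \cite{AFLXZ} proved $C^\infty$-rigidity for non-Brjuno ones. We use two of their ideas: the bound on the area of free discs, and the control of $\|Df^n\|$ by a finite-time closing lemma. Section \ref{S:growth} is a version of their growth gap with an explicit constant, on a surface with boundary; compare also \cite{WY}.

\subsubsection{The questions of Herman and Bramham}
Herman's question has a positive answer near $R_\alpha$ \cite{FK09}. Bramham \cite{Br} asked whether all smooth pseudo-rotations are $C^0$-rigid. Liu, Wang and Yu \cite{LWY} and Wang and Yu \cite{WY} recently constructed non-rigid examples of regularity below $C^2$, from Denjoy dynamics on a circle. The case of class $C^k$, $k\ge2$, with Brjuno rotation number is listed as open in \cite{WY}. Theorem \ref{T2} and Corollary \ref{C2}, on the annulus and likewise on the disc, give negative answers to the $C^\infty$ cases of Questions 6, 7, 8, 13 and 15 of \cite{FK18}.

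\subsection{Outline of the constructions}
For Theorem \ref{T1}, we first show that the derivatives of a suitable iterate $f^q$ are smaller than any power of $1/\|q\alpha\|$. Then $f^q$ is near the identity, and it moves every point by at least $\|q\alpha\|^{10}$. An interpolating vector field in the sense of Gelfreich and Vieiro \cite{GV} gives a function without critical points that is almost invariant under $f$. The conjugacy is given by the action-angle coordinates of this function.

For Theorem \ref{T2} we use successive conjugations, as Anosov and Katok do \cite{AK70}, but we keep $\alpha$ fixed. Convergence comes from amplification instead of from good rational approximations. Suppose the current conjugacy contains a horizontal shear $S$ of tiny thickness $\delta$. A vertical shear $V$ of amplitude $\delta$ is a $C^r$-small perturbation. Depending on where it is inserted, it acts in the linearizing coordinates as $V$ or as $S^{-1}VS$, and both are large at the scale $\delta$. As $S$ commutes with $R_\alpha$, these two moves are available at each return of an orbit. We combine them into a much thinner horizontal shear and then undo them. The new map is again conjugate to $R_\alpha$, and the process can be repeated. Amplification of small perturbations is familiar from rescaling near homoclinic tangencies \cite{GTS}; here it takes place without periodic points.

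\section{Preliminaries}

\subsection{Best rational approximations}
Write $\|t\|=d(t,\Z)$. We use the standard facts that $q_n$ grows at least exponentially, that $\|q_n\alpha\|<1/q_{n+1}$, and that
\begin{equation}\label{sep}
\|t\alpha\|>\frac1{2q_n}\qquad\text{for }0<|t|<q_n .
\end{equation}

\begin{lemma}\label{L:arith}
Each $\cA_\kappa$ contains all non-Brjuno numbers and some Brjuno numbers.
\end{lemma}
\begin{proof}
Let $\alpha\notin\cA_\kappa$. The terms of the Brjuno series with $\log q_{n+1}\le\sqrt{q_n}$ have finite sum. If $n<n'<n''$ are three large indices of the other kind, then $q_{n''}>e^{q_n}$. So at most two large indices of that kind share a value of $\log^*q_n$, and the remaining terms have sum $O(\sum_j\kappa^{-j})$. Thus $\alpha$ is Brjuno.

The partial quotients $a_{n+1}=\lceil e^{q_n/n^2}\rceil$ define a Brjuno number with $\log^*q_n\ge n/2-O(1)$. This number lies in every $\cA_\kappa$.
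\end{proof}

\subsection{Estimates for compositions}
The letters $C,C_r$ denote constants which may change from line to line. We use the interpolation inequality $\|u\|_{C^r}\le C\|u\|_{C^0}^{1-r/s}\|u\|_{C^s}^{r/s}$ freely.

For $f\in\diff$ let $\Gamma_n=\Gamma_n(f):=\max_{0\le k\le n}\|Df^k\|_{C^0}$. Differentiate $f^{k+1}=f\circ f^k$ and solve the resulting linear recursion for the highest derivative. By induction on $r$ this gives
\begin{equation}\label{iter}
\|D^2f^n\|_{C^0}\le Cn\Gamma_n^3,\qquad \|Df^n\|_{C^r}\le C(n\Gamma_n)^{C_r},
\end{equation}
where $C$ depends only on $r$ and a bound for finitely many derivatives of $f$.

Let $\langle h\rangle_r$ be the norm of the operator $u\mapsto u\circ h$ on $C^r(\A)$. It is submultiplicative. For area preserving $h$, each of $\langle h\rangle_r$, $\langle h^{-1}\rangle_r$ and $\|Dh\|_{C^{r-1}}$ is polynomially bounded by each of the others. If $\|\nu-\id\|_{C^r}\le1$, the chain rule gives $\langle\nu\rangle_r\le1+C_r\|\nu-\id\|_{C^r}$ and
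\begin{equation}\label{conj}
\|h\nu h^{-1}-\id\|_{C^r}\le C_r\langle h\rangle_{r+1}^{C_r}\,\|\nu-\id\|_{C^r}.
\end{equation}
In particular, if $\sum_j\|\sigma_j-\id\|_{C^r}<\infty$ for every $r$, then $\sigma_j\cdots\sigma_1$ converges in $\diff$.

\subsection{Pseudo-rotations}
Let $\tilde\A=\R\times[-\frac12,\frac12]$ and $T(x,y)=(x+1,y)$. If $G$ is a lift of a pseudo-rotation, all its orbits have the same irrational rotation number $\rho(G)$; see \cite{F88,FH} and \cite[\S2]{BZ}.

We need Franks' lemma \cite[Proposition 1.3]{F88}. Let $G$ be an orientation preserving homeomorphism of the plane, and let $D_0,\dots,D_l=D_0$ be open discs, pairwise equal or disjoint, with $G(D_i)\cap D_i=\emptyset$. If for each $i<l$ some positive iterate of $D_i$ meets $D_{i+1}$, then $G$ has a fixed point. Part (a) of the next lemma is from \cite{AFLXZ}.

\begin{lemma}\label{L:discs}
Let $G$ be a lift of a pseudo-rotation, and let $D\subset\operatorname{int}\tilde\A$ be an open topological disc of diameter less than $1$.
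\begin{enumerate}
\item[(a)] If $\omega(D)>|\rho(G)|$, then $G(D)\cap D\ne\emptyset$.
\item[(b)] If $|\rho(G)|>1$ and $G(D)\cap D\neq\emptyset$, then $\operatorname{diam}(D\cup G(D))\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
By symmetry let $\rho(G)>0$. Suppose $G(D)\cap D=\emptyset$. By recurrence, some positive iterate of $D$ meets some $T^kD$ with $k>0$. Then no positive iterate of $D$ meets a $T^kD$ with $k\le0$, for otherwise translates of $D$ would form a chain as in Franks' lemma. So each return to the projection of $D$ advances an orbit by at least one turn. The frequency of visits is therefore at most $\rho(G)$, and the ergodic theorem gives (a).

If (b) failed, then $G'=T^{-1}G$ would satisfy $\rho(G')>0$, $G'(D)\cap D=\emptyset$ and $G'(D)\cap T^{-1}D\ne\emptyset$. We have just excluded this.
\end{proof}

\begin{lemma}\label{L:easy}
For every irrational $\alpha$ we have $\overline{\Oa}\subset\Fa$.
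\end{lemma}
\begin{proof}
A map in the closure has rotation number $\alpha$ on $\partial\A$. If it had a periodic point, a lift of some iterate would fix a point $z$ and have boundary rotation number of modulus greater than $1$. The corresponding lifts for nearby elements of $\Oa$ would violate Lemma \ref{L:discs}(b), for $D$ a small disc or half-disc at $z$.
\end{proof}

\section{Growth of the derivatives}\label{S:growth}

\begin{prop}\label{P:closing}
Let $L$ be larger than an absolute constant. Let $g$ be a pseudo-rotation with $\|Dg\|\le L$ and $\|D^2g\|\le L^5$ on $\A$, and with $\|Dg\|\le L^{1/2}$ on $\partial\A$. Then $\|Dg^m\|\le L^{0.99m}$ for all $m\ge L^{61}$.
\end{prop}
\begin{proof}
Otherwise there are an orbit $(z_t)$ and unit vectors $u_t$ with
\[
Dg(z_t)u_t=L^{\lambda_t}u_{t+1},\qquad\lambda_t\le1,\qquad \sum_{0\le t<m}(1-\lambda_t)<\frac m{100}.
\]

\textbf{Step 1: a good return.} Call $t$ \emph{good} if $\sum_{a\le s<b}(1-\lambda_s)\le(b-a)/10$ whenever $0\le a\le t\le b\le m$. Cover the other times by intervals $[a,b]$ violating this inequality, with no point in more than two of them. Each has at most $2(b-a)$ integer points, so at most $0.4m$ times are not good.

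The unit tangent bundle is covered by $O(L^{60})$ sets of diameter $L^{-20}$. Hence, after shifting time, there are good times $0<l$ with $d(z_0,z_l)\le L^{-20}$ and $|u_0-u_l|\le L^{-20}$. Since $\lambda_0\ge0.9$, the point $z_0$ is at distance at least $L^{-5}$ from $\partial\A$.

Extend $(z_t,u_t,\lambda_t)_{0\le t<l}$ periodically, and put $d(t)=d(t,l\Z)$. Enlarging $[k,t]$ until it contains a multiple of $l$, we get
\begin{equation}\label{Pi}
\Pi(k,t):=\prod_{k\le s<t}L^{-\lambda_s}\le L^{-0.9(t-k)+0.1\min(d(k),d(t))}\qquad(k\le t).
\end{equation}

\textbf{Step 2: closing.} Extend $g$ to a $C^2$ map near $\A$ with $\|D^2g\|\le CL^5$. Let $\zeta_t=(a_t,b_t)$ be a small $l$-periodic sequence. The points $z_t+a_tu_t+b_tu_t^\perp$ form an orbit exactly when
\[
a_{t+1}-L^{\lambda_t}a_t-c_tb_t=e^1_t(\zeta_t),\qquad b_{t+1}-L^{-\lambda_t}b_t=e^2_t(\zeta_t).
\]
Here $|c_t|\le L$, $e_t(0)=0$ and $\|De_t(\zeta)\|\le CL^5|\zeta|$. The exception is $t\equiv-1$ mod $l$, where $e_t$ has additional terms whose value at $0$ is at most $L^{-20}$ and whose derivative is at most $L^{-19}$.

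For given periodic right hand sides, the periodic solution is
\[
b_t=\sum_{k<t}\Pi(k+1,t)\,e_k^2,\qquad a_t=-\sum_{k\ge t}\Pi(t,k+1)\,(e^1_k+c_kb_k).
\]
Put $\|\zeta\|_\gamma=\max_tL^{\gamma d(t)}|\zeta_t|$. From \eqref{Pi} and $d(k)\ge d(t)-|t-k|$ we get $\|b\|_{0.7}\le L\|e\|_{0.8}$, and then $\|\zeta\|_{0.4}\le\|\zeta\|_{0.6}\le L^3\|e\|_{0.8}$.

On the ball $\|\zeta\|_{0.4}\le L^{-10}$, the map $\zeta\mapsto e(\zeta)$ is $CL^{-5}$-Lipschitz into the norm $\|\cdot\|_{0.8}$, and $\|e(0)\|_{0.8}\le L^{-19}$. The contraction principle gives a periodic orbit through a point within $L^{-10}$ of $z_0$. That point lies in $\A$, a contradiction.
\end{proof}

\begin{prop}\label{P:growth}
If $\alpha\in\cA_{1.01}$ and $f\in\Fa$, then
\begin{equation}\label{slow}
\liminf_{n\to\infty}\frac{\log\big(q_n\Gamma_{q_n}(f)\big)}{\log q_{n+1}}=0 .
\end{equation}
\end{prop}
\begin{proof}
Fix $\gamma_0\ge1$ with $\Gamma_n\le e^{\gamma_0n}$ for all $n$. This bound gives \eqref{slow} if $q_n^{-1}\log q_{n+1}$ is unbounded. So assume $\log q_{n+1}=O(q_n)$. It suffices to prove
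\begin{equation}\label{gap}
\log\Gamma_N\le CN\cdot1.01^{-\log^*N}.
\end{equation}

Let $\varphi$ be the restriction of $f$ to a boundary circle. Denjoy's inequality bounds $|\log(\varphi^q)'|$ uniformly over denominators $q$. The largest denominator $q\le\sqrt n$ satisfies $q\ge\log n/C$. Hence $|\log(\varphi^k)'|\le C(n/q+q)\le Cn/\log n$ for $k\le n$. On the circle, $Df$ is triangular with diagonal entries $(\varphi')^{\pm1}$. Therefore $\|Df^n\|\le e^{Cn/\log n}$ on $\partial\A$.

Let $n_0$ be large, $n_{j+1}=\lceil e^{63\gamma_0n_j}\rceil$ and $\gamma_j=1.01^{-j}\gamma_0$, so that $\gamma_j\ge(\log n_j)^{-1/2}$. We show by induction that $\Gamma_N\le e^{\gamma_jN}$ for $N\ge n_j$. Assume this for $j$, and put $n=n_j$ and $L=e^{\gamma_jn}\ge n$. By \eqref{iter} and the boundary estimate, Proposition \ref{P:closing} applies to $g=f^n$. For $N\ge n_{j+1}\ge nL^{62}$ it gives
\[
\Gamma_N\le L^{1+\max(0.99N/n,\,L^{61})}=L^{1+0.99N/n}\le e^{\gamma_{j+1}N}.
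\]
As $\log^*n_j\le j+O(1)$, this proves \eqref{gap}.
\end{proof}

\section{Construction of approximants}

Theorem \ref{T1} follows from Lemma \ref{L:easy}, Proposition \ref{P:growth} and the next result.

\begin{thm}\label{T3}
Let $\alpha$ be irrational. If $f\in\Fa$ satisfies \eqref{slow}, then there are $h_j\in\diff$ and $n_j\to\infty$ satisfying \eqref{three}.
\end{thm}

Let $q$ run through denominators realizing \eqref{slow}, and put $\beta=\|q\alpha\|$. All estimates in this section are meant for large $q$. Let $G$ be the lift of $f^q$ with $|\rho(G)|=\beta$, and let $v=G-\id$.

By \eqref{iter}, $\|DG\|_{C^r}\le\beta^{-o(1)}$ for each $r$. Lemma \ref{L:discs}(a), applied to round discs of radius $\sqrt\beta$, gives $\|v\|_{C^0}\le\beta^{1/2-o(1)}$. By interpolation,
\begin{equation}\label{small}
\|v\|_{C^r}\le\eps:=\beta^{1/3}\qquad\text{for each fixed }r.
\end{equation}
This is the third limit in \eqref{three}.

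\subsection{A lower bound on the displacement}

\begin{lemma}\label{L:lower}
We have $|v|\ge\beta^{10}$ everywhere.
\end{lemma}
\begin{proof}
Suppose $|v(z_0)|\le\delta:=\beta^{10}$. Since $\det DG=1$, we have $\det Dv=-\operatorname{tr}Dv$. We claim that $|\operatorname{tr}Dv(z_0)|\le\delta^{1/3}$.

If not, then $\|Dv(z_0)^{-1}\|\le\delta^{-1/3}$. Let $B$ be the closed ball of radius $2\delta^{2/3}$ about $z_0$. If $B\subset\tilde\A$, then $z\mapsto z-Dv(z_0)^{-1}v(z)$ is a contraction of $B$, so $G$ has a fixed point, which is impossible. Hence $B$ contains a boundary point $z_1$, and $|v(z_1)|\le3\delta^{2/3}$. Along that boundary line, $v=(v^1,0)$, where $v^1$ has constant sign and $|\partial_x^2v^1|\le1$. So $(\partial_xv^1)^2\le2|v^1|$ there. As $DG(z_1)$ is triangular,
\[
|\operatorname{tr}Dv(z_1)|=\frac{(\partial_xv^1)^2}{1+\partial_xv^1}(z_1)\le C\delta^{2/3}.
\]
Then $|\operatorname{tr}Dv(z_0)|\le C\delta^{2/3}$ as well, a contradiction. This proves the claim.

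The eigenvalues of $DG(z_0)$ are thus $1+O(\delta^{1/6})$. With $m=\lceil1/\beta\rceil$, it follows that $\|DG(z_0)^k\|\le Cm$ for $k\le m$. For $\zeta_k=G^k(z)-z_0$ and $k\le m$, Taylor's formula gives
\[
|\zeta_k|\le Cm|\zeta_0|+Cm^2\big(\delta+\max_{i<k}|\zeta_i|^2\big).
\]
By induction, $|\zeta_k|\le m^{-3}$ if $|\zeta_0|\le m^{-5}$, and $|\zeta_k|\le m^{-6}$ if $\zeta_0=0$. Since $|\rho(G^m)|>1$, this contradicts Lemma \ref{L:discs}(b) for $G^m$ and $D=B(z_0,m^{-5})\cap\operatorname{int}\tilde\A$.
\end{proof}

\subsection{An almost invariant function}

\begin{lemma}\label{L:H}
Fix $N\ge11$. There is a smooth function $H$ on $\A$, constant on each boundary circle, such that for each fixed $r$
\[
\|H\|_{C^r}\le1,\qquad|\nabla H|\ge\beta^{11},\qquad\|H\circ f-H\|_{C^0}\le\beta^N .
\]
\end{lemma}
\begin{proof}
Put $n=3N$, $v_1=v$ and $v_{k+1}=v_k\circ G-v_k$. By \eqref{small}, $\|v_k\|_{C^r}=O(\eps^k)$, and hence $|v_k|\le C\eps^{k-1}|v|$ pointwise. Each $v_k$ is tangent to the boundary. So the maps
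\[
\Phi_t=\id+\sum_{k=1}^n\binom tk v_k,\qquad0\le t\le n,
\]
send $\tilde\A$ into itself. Newton's formula gives $\Phi_j=G^j$ for $j=0,\dots,n$. Also $\partial_t^k\Phi_t=O(\eps^k)$ in $C^1$ for each $k\ge1$. The vector field $X=\partial_t\Phi_t|_{t=0}$ descends to $\A$. It is tangent to $\partial\A$, is $O(\eps)$ in $C^r$, and satisfies $|X|\ge|v|/2$.

Let $F$ be a lift of $f$. For each $z$, the functions
\[
t\mapsto\det D\Phi_t(z)-1,\qquad t\mapsto F(\Phi_t(z))-\Phi_t(F(z))
\]
vanish at $t=0,\dots,n$, and their derivatives of order $n+1$ are $O(\eps^{n+1})$. By Rolle's theorem, so are their first derivatives at $0$. That is,
\[
\operatorname{div}X=O(\eps^{n+1}),\qquad Df\cdot X-X\circ f=O(\eps^{n+1}).
\]
Writing $X=(X^1,X^2)$, set
\[
H_0(x,y)=\int_{-1/2}^yX^1(x,s)\,ds,\qquad H=H_0-(y+\tfrac12)\big(H_0(x,\tfrac12)-H_0(0,\tfrac12)\big).
\]
Then $H$ is constant on each boundary circle and $dH=\omega(X,\cdot)+O(\eps^{n+1})$. Lemma \ref{L:lower} gives the lower bound on $|\nabla H|$. As $f$ preserves $\omega$, we get $d(H\circ f-H)=O(\eps^{n+1})$. Finally, $H\circ f-H$ vanishes on $\partial\A$.
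\end{proof}

\subsection{Action-angle coordinates}
Call a quantity \emph{tame} if it is bounded by $\beta^{-C}$, where $C$ may depend on the order of differentiation involved, but not on $N$.

\begin{lemma}\label{L:AA}
There are $h\in\diff$ and a function $A$ of one variable with $A\circ H\circ h(x,y)=y$, such that all derivatives of $h$ and of $A$ are tame.
\end{lemma}
\begin{proof}
Changing the sign of $H$ if necessary, the field $Y=\nabla H/|\nabla H|^2$ flows from the lower boundary circle to the upper one. So the levels of $H$ are circles. Let $\gamma$ be an integral curve of $Y$ with $H(\gamma(c))=c$. The derivatives of $Y$, and hence of $\gamma$, are tame.

Let $\phi^t$ be the flow of $X_H=(\partial_yH,-\partial_xH)$. Its period on the level $c$ is $\tau(c)=\oint_{H=c}|\nabla H|^{-1}\ge\frac12$. This is the flux of $Y$ across the level. It is tame on the lower boundary, hence on all levels by the divergence theorem.

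Since $dH([X_H,Y])=0$, we have $[X_H,Y]=\varkappa X_H$ with $\varkappa$ tame. Therefore
\[
D\phi^tX_H=X_H\circ\phi^t,\qquad D\phi^tY=(Y+sX_H)\circ\phi^t,\qquad|s|\le|t|\sup|\varkappa| .
\]
So $D\phi^t$ is tame for tame $t$. By \eqref{iter} applied to $\phi^1$, so are the higher derivatives. The implicit function theorem, applied to $\phi^{\tau(c)}(\gamma(c))=\gamma(c)$, shows that the derivatives of $\tau$ are tame.

Let $A(c)=\omega(\{H\le c\})-\frac12$, so that $A'=\tau$. Put
\[
h(x,y)=\phi^{x\tau(c)}(\gamma(c)),\qquad c=A^{-1}(y).
\]
This diffeomorphism has tame derivatives. It preserves $\omega$, because $\omega(X_H,Y)=1$ and $\tau\,dc=dy$. It preserves each boundary circle, so it is isotopic to the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Fix $r$, and then a large $N$. Let $\hat F=(x+u,y+w)$ be the lift of $\hat f=h^{-1}fh$ with rotation number $\alpha$. The derivatives of $u$ and $w$ are tame. We have $w=(A\circ H\circ f-A\circ H)\circ h$, so $|w|\le\beta^{N-C}$, and $\|w\|_{C^1}\le\beta^{N/2-C}$ by interpolation. The identity
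\[
(1+\partial_xu)(1+\partial_yw)-\partial_yu\,\partial_xw=1
\]
then gives $|\partial_xu|\le\beta^{N/2-C}$. Thus $\hat F$ is within $\sigma:=\beta^{N/2-C}$ of the twist
\[
P(x,y)=(x+\varphi(y),y),\qquad\varphi=u(0,\cdot).
\]
Here $\varphi'$ is tame, and $|\varphi(-\frac12)-\alpha|\le\sigma$.

We claim that $|\varphi-\alpha|\le\sigma^{1/5}$. If not, let $n=\lceil4\sigma^{-1/5}\rceil$. By the intermediate value theorem there is $y_0$ such that $k=n\varphi(y_0)$ is an integer with $|k-n\alpha|>1$. For large $N$,
\[
|\hat F^n-P^n|\le n^2\beta^{-C}\sigma\le\sigma^{1/2}.
\]
So $T^{-k}\hat F^n$ moves $(0,y_0)$ by at most $\sigma^{1/2}$. It moves the points within $2\sigma^{1/2}$ of $(0,y_0)$ by at most $n\beta^{-C}\sigma^{1/2}=o(1)$. This contradicts Lemma \ref{L:discs}(b) and proves the claim.

By interpolation, $\|\hat f-R_\alpha\|_{C^r}\le\beta^{N/20-C_r}$. By \eqref{conj}, a bound of the same form holds for $\|f-hR_\alpha h^{-1}\|_{C^r}$. Since $C_r$ does not depend on $N$, both tend to $0$ when $N$ is large. A diagonal choice in $r$ finishes the proof.
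\end{proof}

\section{Construction of non-rigid pseudo-rotations}

In this section we prove Theorem \ref{T2}. We write $R=R_\alpha$.

\subsection{Choice of scales}
Fix a large absolute constant $m_*$.

\begin{lemma}\label{L:scales}
Suppose $\alpha$ lies in no $\cA_\kappa$. There are a nondecreasing sequence of integers $m_j\to\infty$ with $m_1\ge m_*$, and denominators $Q_0<Q_1<\cdots$ with $Q_0$ as large as we wish, such that for $j\ge1$
\[
K_j:=\Big\lfloor\frac{Q_j}{10^7Q_{j-1}}\Big\rfloor\ge m_{j+1}^3,\qquad\log Q_j\le\lambda_jQ_{j-1},\qquad\text{where }\lambda_j:=\prod_{i=1}^j\frac1{10^8m_i}.
\]
\end{lemma}
\begin{proof}
The function $e(q)=\inf_{q_n\ge q}q_n/\log q_{n+1}$ is nondecreasing, and $\log e(q)/\log^*q\to\infty$ by hypothesis. So we can let $m_j\to\infty$ slowly, and then take $Q_0$ large, to ensure that
\begin{equation}\label{e}
e(q)\ge\lambda_{j+2}^{-4}\qquad\text{whenever }q\ge Q_0\text{ and }\log^*q\ge j/4-1.
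\end{equation}
Let $Q_j$ be the largest denominator with $\log Q_j\le\lambda_jQ_{j-1}$. It suffices to show that $Q_j\ge\lambda_{j+2}^{-3}Q_{j-1}$.

Assume this for all smaller indices. Then $\lambda_iQ_{i-1}\ge\sqrt{Q_{i-1}}$ for $i\le j$, and in particular $Q_j\ge Q_{j-1}$. For $i+1<j$, the maximality of $Q_i$ gives $\log Q_{i+1}>\sqrt{Q_{i-1}}$. Hence $Q_{i+4}>e^{Q_i}$ for $i+4<j$, and so $\log^*Q_{j-1}\ge j/4-1$. The logarithm of the denominator following $Q_j$ exceeds $\lambda_jQ_{j-1}$, and is at most $Q_j/e(Q_{j-1})$. Now \eqref{e} gives the required inequality.
\end{proof}

Put $\rho_j=1/(400Q_j)$, $\delta_0=1$ and $\mu_1=e^{4Q_0}$. Define $\delta_j$ and $\mu_j$ for $j\ge1$ by
\[
\delta_j=\mu_j^{-m_j},\qquad\delta_{j+1}=\delta_j\,\mu_j^{-K_j-1}.
\]
Then $\log\mu_{j+1}/\log\mu_j$ lies between $K_j/m_{j+1}$ and $3K_j/m_{j+1}$. By induction, $\log\mu_j\ge4\lambda_jQ_{j-1}$. We obtain, for $j\ge1$,
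\begin{equation}\label{scales}
\begin{gathered}
K_j\le Q_j\le\mu_j^{1/4},\qquad\delta_{j-1}^{-1}\le\mu_j,\\
\mu_j^{m_{j+1}^2}\le\mu_{j+1}\le\mu_j^{K_j/2},\qquad\delta_j^{-K_j}\le\mu_{j+1}^{m_{j+1}^2}.
\end{gathered}
\end{equation}

\subsection{Words in two shears}
Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-20,20]$ and supported in $[-30,30]$. Put $\psi(s)=s\chi(s)$. A \emph{profile} is a smooth odd function $\phi$ supported in $[-30,30]$ with $|\phi|\le30$. In the $(X,Y)$-plane define
\[
S(X,Y)=(X+\psi(Y),Y),\qquad V_\phi(X,Y)=(X,Y-\phi(X)),\qquad U_\phi=S^{-1}V_{-\phi}S .
\]
We call $V_\phi$ a \emph{letter of the first kind} and $U_\phi$ a \emph{letter of the second kind}. A \emph{word} is a finite sequence of letters, and also denotes their composition. Its \emph{prefixes} are the compositions of its initial segments, in the order of application. The inverse word is obtained by reversing the order and negating the profiles.

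\begin{lemma}\label{L:words}
Let $\mu$ be larger than an absolute constant, let $1\le K\le\mu^{1/4}$ be an integer, and let $0<b\le10^{-3}$. There are words $W$ and $E$, of lengths $6K+3$ and $24K$, whose profiles satisfy $\|\phi\|_{C^r}\le C_r\mu^{2r}$, with the following properties.
\begin{enumerate}
\item[(a)] $W(X,Y)=(X+b\psi(\mu^{K+1}Y),Y)$ for $|X|,|Y|\le\frac18$.
\item[(b)] Every prefix of $W$ fixes the origin and is $\mu^{3K}$-Lipschitz.
\item[(c)] If $|X|\le\mu^{-8K-1}$, then $E(X,0)=(\mu^{8K}X,0)$, and every prefix of $E$ sends $(X,0)$ to within $2\mu^{8K}|X|$ of the origin.
\item[(d)] Every prefix of $E$ has derivative of norm at most $\mu^{3K}$ on the set $\{|X|\ge\mu^{-K},\ |Y|\le\mu^{-K-1}\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textbf{Step 1: a hyperbolic block.} Put $\xi=-X$, $\eta=X+Y$ and $Z=\eta-\xi$, so that $Y=\eta+\xi$. As long as $|Y|\le20$ before and after the letter is applied,
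\begin{equation}\label{shears}
V_\phi(\xi,\eta)=(\xi,\eta+\phi(\xi)),\qquad U_\phi(\xi,\eta)=(\xi+\phi(\eta),\eta).
\end{equation}
Fix a smooth odd nondecreasing function $\theta$, with $\theta(s)=s$ on $[-1,1]$ and $\theta=2$ on $[3,\infty)$. For $0<\eps\le1$ let $A_\eps=V_{\phi_1}U_{\phi_2}V_{\phi_1}$, where
\[
\phi_1(s)=\frac{\mu-1}{\mu+1}\,\eps\,\theta\Big(\frac s\eps\Big)\chi(s),\qquad
\phi_2(s)=\eps\,\theta\Big(\frac{\mu-\mu^{-1}}2\cdot\frac s\eps\Big)\chi(s).
\]
Suppose $|Z|\le\eps$ and $|Y|\le\eps/\mu$. The three letters successively replace $\eta$ by $(\mu Y+Z)/(\mu+1)$, then $\xi$ by $(\mu Y-Z/\mu)/2$, then $\eta$ by $(\mu Y+Z/\mu)/2$. The arguments of $\theta$ stay in $[-1,1]$. So in the coordinates $(Z,Y)$,
\begin{equation}\label{lin}
A_\eps(Z,Y)=(Z/\mu,\mu Y)\qquad\text{for }|Z|\le\eps,\ |Y|\le\eps/\mu .
\end{equation}
Each letter of $A_\eps$ moves $\xi$ or $\eta$ by at most $2\eps$. On the square $|\xi|,|\eta|\le6$ these letters preserve the product order in $(\xi,\eta)$. From now on $\eps=\mu^{-1/2}$, so that $48\eps K\le1$.

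\smallskip
\textbf{Step 2: the word $W$.} Let
\[
B=A_\eps^{K-1}A_1,\qquad\Sigma=V_{-\psi}U_\phi V_\psi,\qquad W=B^{-1}\Sigma B,
\]
where $\phi(s)=-b\mu^{-K}\psi(\mu s)$. On the square $|\xi|,|\eta|\le6$, formula \eqref{shears} shows that $\Sigma(X,Y)=(X+b\mu^{-K}\psi(\mu Y),Y)$. Points with $|Z|,|Y|\le1$ stay in this square under all prefixes of $B$. By \eqref{lin},
\[
B(Z,Y)=(\mu^{-K}Z,\mu^KY)\qquad\text{for }|Z|\le1,\ |Y|\le\eps\mu^{-K}.
\]

Now let $|X|,|Y|\le\frac18$, so that $|Z|\le\frac38$. If $|Y|\le\eps\mu^{-K}$, then
\[
\Sigma B(Z,Y)=B\big(Z+2b\psi(\mu^{K+1}Y),Y\big),
\]
which is (a). If $Y>\eps\mu^{-K}$, compare the point with $(Z,\eps\mu^{-K})$ in the product order. Its image under $B$ has $Y$-coordinate at least $\eps>30/\mu$, and so is fixed by $\Sigma$. Hence $W$ fixes the point, while $\psi(\mu^{K+1}Y)=0$. The case $Y<-\eps\mu^{-K}$ is symmetric. This proves (a).

The word $W$ has $2K$ letters with Lipschitz constant $O(\mu)$, and the others have Lipschitz constant $O(1)$. All letters are odd maps. This gives (b).

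\smallskip
\textbf{Step 3: the word $E$.} Let $E=A_\eps^{-8K}$. Its prefixes change $Y$ by at most $1$. So \eqref{shears} applies along all orbits starting in $|Y|\le1$. The reflection $\xi\mapsto-\xi$ exchanges $Y$ and $Z$, and conjugates each shear in \eqref{shears} to its inverse. Hence
\[
A_\eps^{-1}(Z,Y)=(\mu Z,Y/\mu)\qquad\text{for }|Y|\le\eps,\ |Z|\le\eps/\mu.
\]
Moreover $\phi_1,\phi_2\ge0$ on $[0,\infty)$. So on the quadrant $\xi\le0\le\eta$, no letter of $E$ decreases $-\xi$ or $\eta$. These two facts give (c).

For (d) we may assume $X\ge\mu^{-K}$, so that $-\xi,\eta\ge\mu^{-K}/2$. We claim that $\eta\ge\eps/2$ after $K$ blocks, and hence at all later times. This is clear if $\eta$ has exceeded $1$. Otherwise $|\xi|\le3$ during these blocks, and their letters preserve the product order in $(-\xi,\eta)$. The claim then follows by comparison with the orbit of $(Z,Y)=(\eps\mu^{-K},0)$.

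Where $\eta\ge\eps/2$, the factor $\theta$ in $\phi_2(\eta)$ is constant, so every letter has derivative $O(1)$ there. The derivative of a prefix is thus at most $C^{24K}\mu^K\le\mu^{3K}$.
\end{proof}

\subsection{The conjugacies}
At stage $j\ge1$ we use the coordinates $x=\rho_jX$, $y=\delta_jY$. In them, $S$ becomes
\[
S_j(x,y)=(x+\rho_j\psi(y/\delta_j),y),
\]
which we regard as a diffeomorphism of $\A$. It commutes with $R$. Put
\begin{gather*}
I_j=\{t\in\Z:|t|<Q_j/2\},\qquad\cW_j=\{|x|\le\rho_j/8,\ |y|\le\delta_j/8\}\qquad(j\ge0),\\
\Omega_j=\{|x|<100\rho_j,\ |y|<\delta_{j-1}/8\}\qquad(j\ge1).
\end{gather*}
By \eqref{sep}, the sets $R^t\Omega_j$, $t\in I_j$, are pairwise disjoint.

We realize $V_\phi$ on $\A$ as the time-one map $V^j_\phi$ of the Hamiltonian
\[
\rho_j\delta_j\,\chi(300y/\delta_{j-1})\int_{-\infty}^{x/\rho_j}\phi(s)\,ds .
\]
This has compact support in $\Omega_j$, because $\phi$ is odd. We realize $U_\phi$ as $S_j^{-1}V^j_{-\phi}S_j$, whose support also lies in $\Omega_j$.

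Let $W_j$ and $E_j$ be the realizations of the words of Lemma \ref{L:words}, with $\mu=\mu_j$, $K=K_j$ and $b=\rho_{j+1}/\rho_j$. By \eqref{scales}, the Hamiltonian vector fields of their letters have $C^r$-norm at most $\delta_j\mu_j^{C_r}$. Their $C^1$-norm is at most $1$, as $m_*$ is large. Hence
\begin{equation}\label{letter}
\|V^j_\phi-\id\|_{C^r}\le\delta_j\mu_j^{C_r}=\mu_j^{C_r-m_j}.
\end{equation}
Each letter changes $Y$ by at most $30$, and $\delta_{j-1}/\delta_j\ge\mu_j^{m_j-1}$. So orbits starting in $|Y|\le1$ never meet the cut-off in $y$, and the conclusions of Lemma \ref{L:words} hold there for $W_j$ and $E_j$. In particular,
\begin{equation}\label{next}
W_j=S_{j+1}\qquad\text{on }\cW_j .
\end{equation}

We now construct $k_j\in\diff$, supported in $|y|\le\frac18$, and times $t_j^1,t_j^2\in I_j$ such that
\begin{equation}\label{windows}
k_j=\id\ \text{ on }R^{t_j^1}\cW_j,\qquad k_j=S_{j+1}\ \text{ on }R^{t_j^2}\cW_j .
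\end{equation}
For $j=0$ take $t_0^1=0$ and $t_0^2=1$. Multiply the Hamiltonian $\rho_1\delta_1\int_{-\infty}^{y/\delta_1}\psi$ of $S_1$ by a function of $x$ which equals $1$ on $|x-\alpha|\le\rho_0$ and is supported in $|x-\alpha|<100\rho_0$. Let $k_0$ be the time-one map.

Let $j\ge1$, and suppose $k_{j-1}$ is given. Call an integer $s$ a \emph{pass} if $0<|s|\le Q_j/4$ and $\|s\alpha\|\le\rho_{j-1}/16$. For a pass $s$ we have
\begin{equation}\label{pass}
R^s\Omega_j\subset\cW_{j-1}.
\end{equation}
By \eqref{sep}, the sets $s+I_{j-1}$, with $s$ a pass or $s=0$, are pairwise disjoint. They lie in $I_j$ and avoid its end points.

Divide the circle into $6400Q_{j-1}$ equal arcs. One of them contains at least $Q_j/(25600Q_{j-1})$ of the points $t\alpha$ with $0\le t\le Q_j/4$. Taking differences, we find at least $36K_j+6$ positive passes, and as many negative ones.

Assign the letters of $E_j$, in order, to an increasing sequence of negative passes. Assign the letters of $E_j^{-1}$, then of $W_j$, then of $W_j^{-1}$, to an increasing sequence of positive passes. If a letter of the $i$-th kind is assigned to $s$, let $\ell_t$ be this letter for $t=s+t^i_{j-1}$. For all other $t\in I_j$ let $\ell_t=\id$. Put
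\[
w_{j,t}=\ell_t\,\ell_{t-1}\cdots\ell_{\min I_j},\qquad
k_j=\begin{cases}R^tw_{j,t}R^{-t}&\text{on }R^t\Omega_j,\ t\in I_j,\\ \id&\text{elsewhere.}\end{cases}
\]
Every $w_{j,t}$ is a prefix of $E_j$ or of $W_j$. It equals $\id$ at both ends of $I_j$, and
\begin{equation}\label{plateau}
w_{j,t}=E_j\qquad\text{for }t\in I_{j-1}.
\end{equation}
Choose $t^1_j$ and $t_j^2$ where $w_{j,t}$ equals $\id$ and $W_j$ respectively. Then \eqref{windows} follows from \eqref{next}, since $S_{j+1}$ commutes with $R$. This completes the induction.

Set $h_{-1}=\id$, $h_j=k_0k_1\cdots k_j$ and $f_j=h_jRh_j^{-1}\in\Oa$.

\subsection{Convergence}
Constants may now depend on $k_0$, but not on $j$. A letter at stage $j$ satisfies $\langle\ell_t\rangle_r\le\delta_j^{-C_r}$. Hence $\langle k_j\rangle_r\le\delta_j^{-C_rK_j}$. By \eqref{scales}, and since $\log\mu_j$ grows at least geometrically,
\begin{equation}\label{hbound}
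\langle h_j\rangle_r\le\mu_{j+1}^{C_rm_{j+1}^2}\le\mu_{j+2}^{C_r}.
\end{equation}

\begin{prop}\label{P:conv}
The maps $f_j$ converge in $\diff$.
\end{prop}
\begin{proof}
Since $w_{j,t}=\id$ at both ends of $I_j$, we have
\[
k_jRk_j^{-1}R^{-1}=\prod_{t\in I_j}R^t\ell_tR^{-t},
\]
a product of maps with disjoint supports. We conjugate each factor by $k_{j-1}$, using \eqref{pass} and \eqref{windows}.

If $\ell_t=V^j_\phi$ is of the first kind, then $k_{j-1}=\id$ on the support of the factor. So the factor is unchanged.

If $\ell_t=S_j^{-1}V^j_{-\phi}S_j$ is of the second kind, then $k_{j-1}=S_j$ on the support of the factor. As $S_j$ commutes with $R$, the factor becomes $R^tV^j_{-\phi}R^{-t}$.

Therefore
\[
f_j=\big(h_{j-2}\,\nu_j\,h_{j-2}^{-1}\big)f_{j-1},
\]
where $\nu_j$ is a product of translates of maps $V^j_{\pm\phi}$ with disjoint supports. By \eqref{letter}, \eqref{hbound} and \eqref{conj},
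\[
\|h_{j-2}\,\nu_j\,h_{j-2}^{-1}-\id\|_{C^r}\le\mu_j^{C_r-m_j}
\]
for large $j$. Since $m_j\to\infty$, this is summable for every $r$.
\end{proof}

Let $f=\lim f_j\in\overline{\Oa}$. It is a pseudo-rotation by Lemma \ref{L:easy}, and it equals $R$ near $\partial\A$.

\subsection{An asymptotic pair}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $d_0=\mu_1^{-2}$, $d_j=\mu_j^{-8K_j}d_{j-1}$ and $p_j^\pm=(\pm d_j,0)$. By \eqref{scales} we have $d_{j-1}\le\mu_j^{-2}$, and so $d_j/\rho_j\le\mu_j^{-8K_j-1}$. Parts (b) and (c) of Lemma \ref{L:words}, together with $\delta_j\le\rho_j$, give
\begin{equation}\label{pair}
E_j(p_j^\pm)=p_{j-1}^\pm,\qquad|w_{j,t}(p_j^\pm)|\le2d_{j-1}\quad(t\in I_j).
\end{equation}
By \eqref{plateau}, the two distinct points $z^\pm=h_j(p_j^\pm)$ do not depend on $j$. For $t\in I_j$,
\[
f_j^t(z^\pm)=h_{j-1}R^tw_{j,t}(p_j^\pm).
\]
For $t\in I_{j-1}$ this equals $f_{j-1}^t(z^\pm)$, again by \eqref{plateau}. Hence $f^t(z^\pm)=f_j^t(z^\pm)$ for all $t\in I_j$.

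Now let $j\ge1$ and $t\in I_{j+1}\setminus I_j$. By \eqref{pair}, both points $f^t(z^\pm)$ lie in $h_{j-1}k_j(D)$, where $D$ is the closed disc of radius $2d_j$ about $(t\alpha,0)$.

We bound $Dk_j$ on $D$. Outside the sets $R^s\Omega_j$, $s\in I_j$, the map $k_j$ is locally the identity. So let $z\in D\cap R^s\Omega_j$. Since $0<|t-s|<Q_{j+1}$, it follows from \eqref{sep} and \eqref{scales} that the stage $j$ coordinates of $R^{-s}z$ satisfy
\[
|X|\ge\frac1{2Q_{j+1}}-2d_j\ge\mu_j^{-K_j},\qquad|Y|\le\frac{2d_j}{\delta_j}\le\mu_j^{-K_j-1}.
\]
Parts (b) and (d) of Lemma \ref{L:words} give $\|Dk_j(z)\|\le\delta_j^{-1}\mu_j^{3K_j}$. Using \eqref{hbound} for $h_{j-1}$, we conclude that
\[
d\big(f^t(z^+),f^t(z^-)\big)\le4d_j\,\mu_j^{Cm_j^2+m_j+3K_j}\le4\mu_j^{Cm_j^2+m_j-5K_j}.
\]
This tends to $0$, because $K_j\ge m_j^3$ and $m_j\to\infty$.

In particular, no sequence $f^{n_j}$ with $n_j\to\infty$ converges to the identity. Every topological conjugate of a rotation is $C^0$-rigid, so $f$ is not such a conjugate.
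\end{proof}

\end{document}
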